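\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\e}{\varepsilon}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}
\def\<{\langle}
\def\>{\rangle}
\newcommand\qed{\hfill$\square$\medskip}
\begin{document}

\title{An interior gradient estimate for $t$-graphs in the Heisenberg groups and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We carry the interior gradient estimate for Killing graphs over to the sub-Riemannian Heisenberg groups $\He^n$, $n\ge2$, with the sharp exponential dependence on the height. As the main application, every $t$-graph of bounded variation that locally minimizes the sub-Riemannian area is locally Lipschitz. This settles a problem left open by Serra Cassano and Vittone \cite{SV}, who proved local boundedness and found discontinuous minimizers in $\He^1$. We also obtain locally Lipschitz solutions of the Dirichlet problem with continuous boundary data, and a Liouville theorem.
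\end{abstract}

\section{Introduction}

The interior gradient estimate of Bombieri, De Giorgi and Miranda \cite{BDM} is the reason why an area minimizing graph in Euclidean space, a priori only of bounded variation, has no jumps and is locally Lipschitz. Korevaar \cite{K} gave a proof by the maximum principle, which Dajczer, de Lira and Ripoll \cite{DLR} extended to graphs along a Killing field with integrable orthogonal distribution. Their argument rests on two facts. The slope function $w$ is a subsolution, because $1/w$ is the normal component of the Killing field. And in the cutoff $(1-d^2/r^2+u/2u_0)^+$, where $d$ is the distance to the center and $u_0$ is the depth of the graph there, the derivative of the height $u$ dominates that of $d^2$ wherever $w$ is large.

In this paper, we apply these two facts to the regularity problem for area minimizing $t$-graphs in the Heisenberg group $\He^n$. These are Killing graphs for a field whose orthogonal distribution is a contact structure, and their equation is degenerate at every point. The study of the Dirichlet problem goes back to Pauls \cite{P}. Lipschitz minimizers were constructed by Cheng, Hwang and Yang \cite{CHY} for $C^{2,\alpha}$ data on suitably convex domains, in \cite{PSTV} under the bounded slope condition, and in \cite{GPPV} for constant mean curvature. In these results the gradient bound comes from the boundary. With no assumption at the boundary, Serra Cassano and Vittone \cite{SV} proved that minimizers are locally bounded. They showed that continuity fails in $\He^1$ and left the case $n\ge2$ open. Pozuelo and Verzellesi \cite{PV} proved interior gradient estimates in the Riemannian Heisenberg groups, but these do not pass to the sub-Riemannian limit. To our knowledge, even the continuity of minimizers has remained unknown for $n\ge2$. We prove that they are locally Lipschitz.
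\vspace{1ex}

Before stating the results we describe the setting.
\vspace{1ex}

Let $J$ be an orthogonal complex structure on $\R^{2n}$. The group $\He^n$ is $\R^{2n}\times\R$ with the product $(y,s)(x,t)=(y+x,s+t-\<Jy,x\>)$. It carries the left invariant contact form $\vartheta=dt+\<Jx,dx\>$. The field $\partial_t$ is Killing for each metric $|dx|^2+\e^{-2}\vartheta^2$, and these metrics converge to the sub-Riemannian one as $\e\to0$. The \emph{$t$-graph} of a function $u$ on a domain $\Omega\subset\R^{2n}$ is $\Sigma=\{(x,u(x)):x\in\Omega\}$. It has mean curvature $H(x)$ if and only if
\be\label{pde}
\dv\nu=H,\qquad \nu=\frac{P}{w},\quad P=Du+Jx,\quad w=\sqrt{\e^2+|P|^2}.
\ee
Here $D$ and $\dv$ are Euclidean, and mean curvatures are not normalized. We write $B_r$ for the ball of radius $r$ centered at the origin. The choice of center is no restriction, since the left translations
\be\label{transl}
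u(x)\mapsto u(x+y)+\<Jy,x\>
\ee
replace $P(x)$ by $P(x+y)$. The point of the following estimate is that it does not depend on $\e$.

\begin{theorem}\label{grad}
Let $n\ge2$ and $0<\e\le r$. Let $u\in C^3(B_r)$ be a nonpositive solution of (\ref{pde}), where $r|H|+r^2|DH|\le\Lambda$. Then there is $C=C(n,\Lambda)$ such that
$$
|Du(0)|\le r\exp\big(C(1+r^{-2}|u(0)|)\big).
$$
\end{theorem}

The exponential dependence cannot be improved, even for $H=0$; see Remark \ref{sharp}.

For $u\in BV_{loc}(\Omega)$ and an open set $U\Subset\Omega$ let
$$
\F(u,U)=|Du+Jx|(U)+\int_UHu\,dx.
$$
The first term, the total variation of the measure $Du+Jx\,dx$, is the sub-Riemannian area of the $t$-graph \cite{SV}. We call $u$ a \emph{local minimizer} if $\F(u,U)\le\F(u+\psi,U)$ for every such $U$ and every $\psi\in BV$ with compact support in $U$. Our main application is the following.

\begin{theorem}\label{reg}
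Let $n\ge2$ and let $H$ be locally Lipschitz in $\Omega$. Then every local minimizer $u\in BV_{loc}(\Omega)$ is locally Lipschitz. If $u\le0$ and $r|H|+r^2|DH|\le\Lambda$ in $B_r\subset\Omega$, then
\be\label{minest}
|Du|\le r\exp\big(C(n,\Lambda)(1+r^{-2}|u|)\big)\quad\mbox{a.e. in } B_{r/2}.
\ee
\end{theorem}

The restriction on $n$ is necessary. If $n=1$ and $Jx=(-x_2,x_1)$, then for any nondecreasing $g$ the function $u=x_1x_2+g(x_2)$ is calibrated on $\{x_1>0\}$ by the constant field $(0,1)$, and hence minimizes area.

As in \cite{DLR}, the estimate applies to continuous boundary data. Let $H_\Gamma$ be the Euclidean mean curvature of $\Gamma=\partial\Omega$ for the inner normal.

\begin{theorem}\label{dir}
Let $\Omega\subset\R^{2n}$, $n\ge2$, be a bounded $C^{2,\alpha}$ domain, and let $H$ be Lipschitz on $\bar\Omega$ with $\sup|H|<\inf H_\Gamma$. For each $\varphi\in C^0(\Gamma)$ there is exactly one local minimizer $u\in C^0(\bar\Omega)$ with $u|_\Gamma=\varphi$, and it is locally Lipschitz in $\Omega$.
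\end{theorem}

The last application concerns entire graphs, for which no regularity is assumed.

\begin{theorem}\label{liou}
Let $n\ge2$ and $H=0$. A local minimizer $u\in BV_{loc}(\R^{2n})$ that is bounded on one side by an affine function is affine.
\end{theorem}

The maximum principle argument of \cite{K,DLR} needs a lower bound for the tangential gradient of the cutoff, and here that bound is only of order $\e$. We keep the cutoff but use it in integrated form, following the scheme of \cite{BDM} and \cite[Chapter 16]{GT}. The derivative that the equation does not control is recovered from $d\vartheta$. This reflects the fact that for $n\ge2$ the horizontal tangent fields of a noncharacteristic hypersurface are bracket generating, which was used in \cite{CCM} for intrinsic graphs already known to be Lipschitz.

We also need a Sobolev inequality on $\Sigma$ that is independent of $\e$ and of the slope. We obtain it by pairing the calibration of $\Sigma$ with a truncated double layer potential. The reduction of differential forms used there is Rumin's \cite{R}; see \cite{BFP} for related $L^1$ estimates. Double layer potentials are used to prove Poincar\'e inequalities on Euclidean boundaries in \cite{TT}.

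\section{The gradient estimate}

We identify vectors with $1$-forms. Then $P$ is the pull-back of $\vartheta$ by $x\mapsto(x,u(x))$, and $dP=\omega$, where $\omega=d\vartheta$ is a constant symplectic form on $\R^{2n}$. The assumption $n\ge2$ enters through the following fact, which is immediate in a symplectic basis:
\be\label{lef}
\omega\wedge{}\ \mbox{ is injective on }\Lambda^1\mbox{ and maps onto }\Lambda^{2n-1}\mbox{ and }\Lambda^{2n}.
\ee
In particular, there are constant $(2n-3)$-forms $\beta_i$ with $df\wedge\omega\wedge\beta_i=\partial_if\,dx$ for all $f$. Integrating $d(g\,df\wedge P\wedge\beta_i)$ for $g$ with compact support gives
\be\label{comm}
\Big|\int g\,\partial_if\,dx\Big|=\Big|\int dg\wedge df\wedge P\wedge\beta_i\Big|
\le C\int|dg\wedge df\wedge P|\,dx.
\ee
By approximation, this holds whenever $u,f,g$ are locally Lipschitz.

We use De Giorgi's iteration in the following form. Let $m(k,s)\ge0$ be nonincreasing in $k$ and nondecreasing in $s$. Suppose that, for some $\theta>0$,
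\be\label{it}
m(l,s')\le\frac{C\,m(k,s)^{1+\theta}}{(l-k)^2(s-s')^2}
\quad\mbox{if } k_0\le k<l\le k_0+1,\ \ \tfrac12\le s'<s\le1.
\ee
Then there is $c=c(C,\theta)>0$ such that
\be\label{it2}
m(k_0,1)\le c\quad\Longrightarrow\quad m(k_0+1,1/2)=0.
\ee
Indeed, $m_i=m(k_0+1-2^{-i},(1+2^{-i})/2)$ satisfies $m_{i+1}\le C'16^im_i^{1+\theta}$. If $m_0$ is small, induction gives $m_i\le16^{-i/\theta}m_0$.

For a solution of (\ref{pde}) we set $a=I-\nu\otimes\nu$, $\partial_\nu=\<\nu,D\>$, $v=\log w$ and
$$
d\mu=w\,dx,\qquad |\nabla f|^2=\<aDf,Df\>,\qquad \Delta f=w^{-1}\dv(w\,aDf).
$$
Equation (\ref{pde}) reads $a^{ij}u_{ij}=Hw$. Since $|\nu|\le1$, the component of $Df$ orthogonal to $P$ has length at most $|\nabla f|$. Hence
\be\label{wedge}
|df\wedge P|\le w|\nabla f|,\qquad |dg\wedge df\wedge P|\le w|\nabla g||\nabla f|.
\ee

\noindent\emph{Proof of Theorem \ref{grad}:}
Replacing $u$, $\e$, $H$ by $r^{-2}u(rx)$, $\e/r$, $rH(rx)$, we may take $r=1$. Constants $C$ depend only on $n$ and $\Lambda$. From $\<aP,P\>\le\e^2$ and $\<\nu,P\>=w-\e^2/w$ we have in $B_1$ that
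\be\label{height}
|\nabla u|\le2,\qquad \<\nu,P\>\ge w-\e,\qquad \partial_\nu u\ge w-2.
\ee
Let $\zeta\ge0$ be Lipschitz with compact support and let $\tau$ be Lipschitz and nondecreasing. Testing (\ref{pde}) with $\zeta\tau(u)$ yields
\be\label{area}
\int\zeta\tau'(u)(w-2)\,dx\le\int|\tau(u)|\,(|D\zeta|+\Lambda\zeta)\,dx.
\ee
The proof has four steps.
\vspace{1ex}

\noindent\emph{Step 1. The slope is a subsolution.}
We have $DP=D^2u+J$ and $D\nu=w^{-1}a\,DP$. Therefore
\be\label{dw}
Dw=(DP)^T\nu=\partial_\nu P-2J\nu,\qquad \partial_\nu\nu=aDv+2w^{-1}J\nu.
\ee
Take the divergence of the second identity. Using $\dv(\partial_\nu\nu)=\partial_\nu H+\tr\big((D\nu)^2\big)$, $w^{-1}J\nu=w^{-2}JP$ and $\dv JP=-2n$, we obtain
$$
\Delta v=|\nabla v|^2+\dv(aDv)
=|\nabla v|^2+\partial_\nu H+\tr\big((D\nu)^2\big)+\frac{4n}{w^2}+\frac4w\<J\nu,Dv\>.
$$
The skew part of $S=w^{-1}a^{1/2}DP\,a^{1/2}$ is $w^{-1}a^{1/2}Ja^{1/2}$, whose squared norm is at most $2n/w^2$. Thus, writing $|\nabla\nu|^2=\sum_i|\nabla\nu_i|^2$,
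$$
\tr\big((D\nu)^2\big)+\frac{4n}{w^2}=\tr(S^2)+\frac{4n}{w^2}\ge|S|^2\ge|a^{1/2}S|^2=|\nabla\nu|^2.
$$
Since $J\nu\perp P$, we have $|\<J\nu,Dv\>|\le|\nabla v|$. It follows that
\be\label{jac}
\Delta v\ge\tfrac12|\nabla v|^2+|\nabla\nu|^2-8w^{-2}-|DH|.
\ee
For $k\ge0$ multiply (\ref{jac}) by $\zeta^2\xi(v)$, where $\xi(v)=\min\{1,(v-k)^+/\delta\}$, and integrate by parts. The term containing $\xi'$ has a favorable sign. Applying Young's inequality and letting $\delta\to0$ gives
\be\label{energy}
\int_{\{v>k\}}\zeta^2(|\nabla v|^2+|\nabla\nu|^2)\,d\mu\le C\int_{\{v>k\}}(\zeta^2+|\nabla\zeta|^2)\,d\mu.
\ee

\noindent\emph{Step 2. The cutoff.}
Let $M=1+|u(0)|$ and, as in \cite{K,DLR},
$$
\phi=\Big(1-2|x|^2+\frac{u}{2M}\Big)^+.
$$
Then $\phi\le1$, $|\nabla\phi|\le C$ and $\{\phi>0\}\subset B_{3/4}\cap\{|u|<2M\}$. Taking for $\tau$ in (\ref{area}) the truncation at $\pm2M$, we get $\mu(\{\phi>0\})\le CM$. Now put
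$$
w_0=4M(4+\Lambda),\quad h=(v-\log w_0)^+,\quad \tau(u)=\min\{(u+M)^+,2\},\quad \eta=\tau(u)\phi^2.
$$
Where $h>0$ and $\phi>0$, we have by (\ref{height}) that $\partial_\nu u\ge w/2$ and $\partial_\nu\phi\ge w/(4M)-4\ge\Lambda$. Thus, almost everywhere on $\{h>0\}$,
$$
\dv(\eta\nu)=\tau'\phi^2\partial_\nu u+\tau\phi\,(2\partial_\nu\phi+H\phi)\ge\tfrac12\tau'\phi^2w.
$$
Multiply by $h$ and integrate by parts. This produces the derivative $\partial_\nu h$, which (\ref{energy}) does not control uniformly in $\e$. We estimate it instead by (\ref{comm}) with $g=\eta\nu_i$, and by (\ref{wedge}):
\begin{align*}
\frac12\int h\,\tau'\phi^2\,d\mu
&\le-\sum_i\int\eta\nu_i\,\partial_ih\,dx
\le C\sum_i\int|\nabla h|\,|\nabla(\eta\nu_i)|\,d\mu\\
&\le C\int_{\{h>0\}}\phi|\nabla v|\,(1+\phi|\nabla\nu|)\,d\mu.
\end{align*}
By (\ref{energy}) with $\zeta=\phi$, the last integral is at most $C\mu(\{\phi>0\})\le CM$.

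Let $\varrho=8|x|^2+|u-u(0)|$, so that $|\nabla\varrho|\le C$ and $\{\varrho\le1\}\subset B_{1/2}$. On $\{\varrho<1\}$ we have $\tau'=1$ and $\phi\ge1/4$. Hence
\be\label{L1}
\int_{\{\varrho<1\}}(v-\log w_0)^+\,d\mu\le CM.
\ee

\noindent\emph{Step 3. A Sobolev inequality.}
We claim that every Lipschitz function $0\le f\le1$ with compact support in $B_{1/2}$ satisfies
\be\label{sob}
\int_{\{f=1\}}\<\nu,P\>\,dx\le C\Big(\int f\,d\mu\Big)^{\frac1{2n+1}}\int(|\nabla f|+f)\,d\mu.
\ee
The left side is at most $\int f\,d\mu$. We may therefore assume that $\int f\,d\mu$ is smaller than a constant depending only on $n$.

Consider on $\He^n$ the dilations $\delta_\lambda(x,t)=(\lambda x,\lambda^2t)$, the gauge $\|(x,t)\|=|x|+|t|^{1/2}$, and the fields
$$
X_i=\partial_i-(Jx)_i\partial_t,\qquad Y_i=\partial_i+(Jx)_i\partial_t.
$$
The flow of $X_i$ is right multiplication by $(se_i,0)$, and that of $Y_i$ is left multiplication by $(se_i,0)$. Lebesgue measure is invariant under translations and inversion, and $|\{\|q\|<s\}|$ is a multiple of $s^{2n+2}$. Hence, for any measurable $U\subset\He^n$ and any $q$,
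\be\label{riesz}
\int_U\|p^{-1}q\|^{-2n-1}dp\le C|U|^{\frac1{2n+2}}.
\ee

Call a form \emph{horizontal} if it is a combination of products of the $dx_i$, with coefficients depending on $(x,t)$. Let $\beta$ be a smooth $j$-form on $\He^n\setminus\{0\}$, where $j\in\{2n-1,2n\}$, such that $\delta_\lambda^*\beta=\lambda^{j-2n}\beta$. Write $\beta=\beta'+\vartheta\wedge\beta''$ with $\beta'$ and $\beta''$ horizontal. Their coefficients are homogeneous under $\delta_\lambda$ of degrees $-2n$ and $-2n-1$, respectively. By (\ref{lef}), a fixed linear right inverse of $\omega\wedge{}$ gives $\beta'=\omega\wedge\gamma$, where $\gamma$ is horizontal with coefficients of degree $-2n$. Then
\be\label{rumin}
\beta-d(\vartheta\wedge\gamma)=\vartheta\wedge\sigma,\qquad
\sigma=\beta''+\sum_idx_i\wedge X_i\gamma,
\ee
where $X_i$ acts on the coefficients. The form $\sigma$ is horizontal with coefficients of degree $-2n-1$. In particular, $|\sigma(q)|\le C\|q\|^{-2n-1}$.

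We use (\ref{rumin}) twice. First take for $\beta$ the pull-back of the normalized volume form of the Euclidean unit sphere by the projection along the orbits of $\delta_\lambda$. We obtain a closed, dilation invariant $2n$-form $\kappa=\vartheta\wedge\sigma_0$ whose integral over that sphere is $1$. Next take $\beta=\iota_{Y_i}\kappa$, which satisfies $\delta_\lambda^*\beta=\lambda^{-1}\beta$. By Cartan's formula,
$$
\mathcal{L}_{Y_i}\kappa=d(\iota_{Y_i}\kappa)=d(\vartheta\wedge\sigma_i),\qquad i=1,\dots,2n.
$$

Denote by a superscript $p$ the pull-back of a form by $q\mapsto p^{-1}q$. This map preserves $\vartheta$ and the $dx_i$. Orient $\Sigma$ as the boundary of $E=\{t>u(x)\}$ and define, for $p\notin\Sigma$,
$$
g(p)=\int_\Sigma f\,\kappa^p.
$$
Differentiating under the integral and applying Stokes' theorem,
$$
X_ig(p)=-\int_\Sigma f\,(\mathcal{L}_{Y_i}\kappa)^p=\int_\Sigma df\wedge\vartheta\wedge\sigma_i^p.
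$$
Since $\vartheta$ pulls back to $P$, we obtain from (\ref{wedge}), with $q=(x,u(x))$, that
\be\label{pot}
|g(p)|\le C\int\frac{f\,d\mu}{\|p^{-1}q\|^{2n+1}},\qquad
|X_ig(p)|\le C\int\frac{|\nabla f|\,d\mu}{\|p^{-1}q\|^{2n+1}}.
\ee

We next compute the jump of $g$ across $\Sigma$. Let $F(x,t)$ be $f(x)$ times a smooth compactly supported function of $t$ that equals $1$ near $u(\bar B_{3/4})$. Apply Stokes' theorem to $F\kappa^p$ on $E$. If $p\in E$, first remove the image of the unit ball under $q\mapsto p\,\delta_s(q)$, and then let $s\to0$. Since $\kappa$ is dilation invariant, this gives
$$
g(p)=\mathbf{1}_E(p)F(p)+\int_EdF\wedge\kappa^p.
$$
The last term is continuous on all of $\He^n$, because it is a sum of group convolutions of the bounded, compactly supported functions $\mathbf{1}_EX_iF$ with the locally integrable coefficients of $\sigma_0$. Therefore $g$ has uniform limits $g^+$ from above and $g^-$ from below on the part of $\Sigma$ over $\bar B_{3/4}$, and $g^+-g^-=f$.

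Let $U=\{|g|>1/4\}$. By (\ref{pot}) this set is bounded, and it lies in $B_{3/4}\times\R$ because $\int f\,d\mu$ is small. By (\ref{riesz}) and (\ref{pot}),
$$
|U|\le4\int_U|g|\le C|U|^{\frac1{2n+2}}\int f\,d\mu,
\qquad\mbox{hence}\qquad
|U|^{\frac1{2n+2}}\le C\Big(\int f\,d\mu\Big)^{\frac1{2n+1}}.
$$
The field $N=\sum_i\nu_i(x)X_i$ on $B_1\times\R$ has Euclidean divergence $H$, and $N(t-u)=-\<\nu,P\>$. Let $\Psi(s)=\operatorname{sign}(s)(|s|-1/4)^+$, so that $\Psi(g)$ vanishes outside $U$. Apply the divergence theorem to $\Psi(g)N$ on $\{|t-u|>\delta\}$ and let $\delta\to0$. Using (\ref{riesz}) and (\ref{pot}) again,
\begin{align*}
\int\big(\Psi(g^+)-\Psi(g^-)\big)\<\nu,P\>\,dx
&\le\int_U\Big(\sum_i|X_ig|+\Lambda|g|\Big)\\
&\le C|U|^{\frac1{2n+2}}\int(|\nabla f|+f)\,d\mu.
\end{align*}
Both factors in the first integral are nonnegative, and $\Psi(g^+)-\Psi(g^-)\ge1/2$ where $f=1$. This proves (\ref{sob}).
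\vspace{1ex}

\noindent\emph{Step 4. Conclusion.}
Let $A(k,s)=\{v>k,\ \varrho<s\}$ and $m(k,s)=\mu(A(k,s))$. Take $\log w_0\le k<l\le k+1$ and $1/2\le s'<s\le1$, and set $s''=(s+s')/2$. The Cauchy--Schwarz inequality and (\ref{energy}), with $\zeta$ a function of $\varrho$, give
$$
\int_{A(k,s'')}|\nabla v|\,d\mu\le\frac{C\,m(k,s)}{s-s'}.
$$
The function
$$
f=\min\Big\{1,\ \frac{(v-k)^+}{l-k},\ \frac{(s''-\varrho)^+}{s''-s'}\Big\}
$$
vanishes outside $A(k,s'')$. It equals $1$ on $A(l,s')$, where $\<\nu,P\>\ge w/2$. Hence (\ref{sob}) yields
$$
m(l,s')\le\frac{C}{(l-k)(s-s')}\,m(k,s)^{1+\frac1{2n+1}},
$$
which implies (\ref{it}). By (\ref{L1}), we have $m(k_0,1)\le c$ for $k_0=\log w_0+CM/c$. Then (\ref{it2}) shows that the open set $A(k_0+1,1/2)$ is empty. Thus $v(0)\le k_0+1\le CM$. Since $|Du(0)|\le w(0)$, the theorem follows.\qed

\section{The applications}

We obtain minimizers as limits of solutions of (\ref{pde}) when $\e\to0$. We begin with the two facts needed for this purpose.
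\vspace{1ex}

\noindent\emph{Compactness.} Let $u_j$ be smooth solutions of (\ref{pde}) in $\Omega$, with parameters $\e_j\to0$ and uniformly Lipschitz mean curvatures $H_j$ converging uniformly to $H$. Assume that $u_j$ is bounded in $L^1(\Omega)$. We claim that $u_j$ and $Du_j$ are locally uniformly bounded, and that any locally uniform limit $u$ of a subsequence is a local minimizer.

Consider a solution in $B_1$, normalized as in Section 2, and let $m(k,s)=|B_s\cap\{u>k\}|$. In (\ref{area}) take $\tau(u)=\min\{1,(u-k)^+/(l-k)\}$ with $0<l-k\le1$, and a cutoff $\zeta$ between $B_{s'}$ and $B_s$. Since $|Du|\le w+1$, the Euclidean Sobolev inequality gives
$$
m(l,s')^{1-\frac1{2n}}\le C\int|D(\zeta\tau(u))|\,dx\le\frac{C\,m(k,s)}{(l-k)(s-s')}.
$$
The same holds for the sets $\{u<-k\}$. By (\ref{it2}), $\sup_{B_{1/2}}|u|\le1+C\|u\|_{L^1(B_1)}$. After dilations and the translations (\ref{transl}), this bound and Theorem \ref{grad} give the first part of the claim.

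Passing to a subsequence, $\nu_j$ converges weakly$^*$ to a field $\nu$ with $|\nu|\le1$ and $\dv\nu=H$. For $0\le\zeta\in C_c^\infty(\Omega)$ we have
$$
\int\zeta\<\nu_j,P_j\>=\int\<\nu_j,\zeta Jx-u_jD\zeta\>-\int\zeta H_ju_j\longrightarrow\int\zeta\<\nu,P\>.
$$
Since $\<\nu_j,P_j\>\ge|P_j|-\e_j$, lower semicontinuity gives $\<\nu,P\>\ge|P|$. Thus
\be\label{cal}
|\nu|\le1,\qquad\dv\nu=H,\qquad P=|P|\nu\quad\mbox{a.e.}
\ee
For $\psi\in C^\infty_c(U)$ it follows that $\int_U|P+D\psi|\ge\int_U\<\nu,P+D\psi\>=\int_U|P|-\int H\psi$. Mollification extends the resulting inequality to $\psi\in BV$ with compact support, and the claim is proved.
\vspace{1ex}

\noindent\emph{Solvability for fixed $\e$.} Let $\Omega$ be a bounded $C^{2,\alpha}$ domain, let $0<\e\le1$, and let $H$ be smooth on $\bar\Omega$ with $|H|\le H_0<\inf H_\Gamma$. Then (\ref{pde}) has a solution in $C^{2,\alpha}(\bar\Omega)\cap C^\infty(\Omega)$ with any smooth boundary data $\varphi$. Moreover, given $\psi\in C^2(\bar\Omega)$, there is $K=K(\Omega,H_0,\psi)$ such that every such solution satisfies
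\be\label{barrier}
|u-\psi|\le\sup_\Gamma|u-\psi|+Kd_\Gamma,
\ee
where $d_\Gamma$ is the distance to $\Gamma$. This is essentially known \cite{CHY,PV}, and we include the short argument.

Suppose that $u-\psi-Kd_\Gamma$ has an interior maximum at $x$. Let $y\in\Gamma$ be a nearest point and $\mathbf n$ the inner normal at $y$. Near $y$, write $\Gamma$ as the graph of a function $b$ over its tangent plane, so that $\tr D^2b(0)=H_\Gamma(y)$. For small $s$ and $\xi\perp\mathbf n$ we have
$$
d_\Gamma(x+\xi+s\mathbf n)\le d_\Gamma(x)+s-b(\xi).
$$
Hence $Du=D\psi+K\mathbf n$ and $D^2u\le D^2\psi-KD^2b$ at $x$. Then $w=K+O(1)$ and $\nu=\mathbf n+O(1/K)$, so that
$$
Hw=a^{ij}u_{ij}\le-KH_\Gamma(y)+O(1).
$$
This is impossible for large $K$. Minima of $u-\psi+Kd_\Gamma$ are excluded in the same way, and (\ref{barrier}) follows. With $\psi=\varphi$, it bounds $u$ in $\Omega$ and $Du$ on $\Gamma$.

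By (\ref{dw}) we have $\dv(wa)=-2J\nu-HP$, and therefore
$$
\Delta u=H\big(\e^2/w+\<\nu,Jx\>\big)+2\<\nu,x\>/w.
$$
Where $w$ is large, $\Delta u$ is bounded and $|\nabla u|^2\ge\e^2|Du|^2/w^2\ge\e^2/4$. If $v+Lu$ has an interior maximum at such a point, then (\ref{jac}) gives $0\ge L^2\e^2/8-C(1+L)$, which is false for large $L$. Thus $u$ is bounded in $C^1(\bar\Omega)$ by a constant depending on $\e$. The bound is uniform for the data $(\lambda H,\lambda\varphi)$ with $0\le\lambda\le1$. By the Leray--Schauder theorem \cite[Theorem 13.8]{GT}, such a bound implies solvability.
\vspace{1.5ex}

\noindent\emph{Proof of Theorem \ref{reg}:}
Since $\F$ is not strictly convex, we must show that the given minimizer is a limit of solutions of (\ref{pde}). Take a ball $B\Subset\Omega$ with $|Du|(\partial B)=0$ and with radius $s$ such that $s|H|\le1$ near $\bar B$. After a translation and a dilation, $B=B_1$ and $|H|\le1$.

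Let $\varphi_j$ and $H_j$ be mollifications of $u$ and $H$ by radial kernels. Then $Z_j=D\varphi_j+Jx$ is the mollification of $Du+Jx$. Since $|Du|(\partial B)=0$, we have
\be\label{strict}
\int_B|Z_j|\to|Du+Jx|(B),\qquad \int_B|\varphi_j-u|+\int_{\partial B}|\varphi_j-u|\to0.
\ee
Here we used that the two traces of $u$ on $\partial B$ agree, and that the trace is continuous under strict convergence in $BV$ \cite[Theorem 3.88]{AFP}.

Let $u_j$ solve (\ref{pde}) in $B$ with $\e=1/j$, mean curvature $H_j$ and boundary data $\varphi_j$. Testing the equation with $u_j-\varphi_j$ gives
\be\label{dual}
\int_B\<\nu_j,P_j\>+\int_BH_ju_j=\int_B\<\nu_j,Z_j\>+\int_BH_j\varphi_j.
\ee
From $\dv x=2n$ we also have $2n\int_B|u_j-\varphi_j|\le\int_B|P_j-Z_j|$. Together with (\ref{dual}), this bounds $P_j$ and $u_j$ in $L^1(B)$. By compactness, $w_j$ is locally uniformly bounded, and a subsequence of $u_j$ converges locally uniformly to a locally Lipschitz function $\bar u$.

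Comparing $u$ with the function that equals $u_j$ in $B$ and $u$ outside, we get
$$
\F(u,B)\le\F(u_j,B)+\int_{\partial B}|\varphi_j-u|.
$$
Thus the left side of (\ref{dual}) is at least $\F(u,B)-o(1)$. In view of (\ref{strict}), this means that $\int_B(|Z_j|-\<\nu_j,Z_j\>)\to0$. Since
$$
|Z_j\wedge\nu_j|^2\le2|Z_j|\big(|Z_j|-\<\nu_j,Z_j\>\big),
$$
we have $Z_j\wedge\nu_j\to0$ in $L^1(B)$. The bound on $w_j$ now gives $Z_j\wedge P_j\to0$ in $L^1_{loc}(B)$. On the other hand, $dZ_j=dP_j=\omega$, and so
$$
d(Z_j\wedge P_j)=\omega\wedge d(u_j-\varphi_j).
$$
Hence $\omega\wedge d(\bar u-u)=0$ in the sense of distributions. By (\ref{lef}), $u-\bar u$ is constant in $B$. Thus $u$ is locally Lipschitz, and after adding a constant to $u_j$ we have $u_j\to u$ locally uniformly in $B$.

To prove (\ref{minest}) we may assume $r=1$. Given $y\in B_{1/2}$, use the above approximation in the ball with center $y$ and radius $s=1/(4+4\Lambda)$. For large $j$ and $|z-y|<s/4$, the function $x\mapsto u_j(z+x)+\<Jz,x\>-1$ is a negative solution in $B_{s/2}$. Theorem \ref{grad} gives $|Du_j(z)|\le\exp(C(1+|u_j(z)|))$, and we let $j\to\infty$.\qed

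\noindent\emph{Proof of Theorem \ref{dir}:}
Choose smooth $\varphi_j$ converging to $\varphi$ uniformly on $\Gamma$. Choose smooth, uniformly Lipschitz $H_j$ converging uniformly to $H$ with $|H_j|\le\sup|H|$. Let $u_j$ be the corresponding solution of (\ref{pde}) with $\e=1/j$. By (\ref{barrier}),
$$
|u_j-\varphi_i|\le\sup_\Gamma|\varphi_j-\varphi_i|+K_id_\Gamma\qquad\mbox{for all } i,j.
$$
Hence a subsequence converges locally uniformly to a locally Lipschitz local minimizer $u$. Letting $j\to\infty$ in the inequality, with $i$ arbitrary, shows that $u$ takes the boundary values $\varphi$ continuously.

Uniqueness follows from the comparison principle (cf.\ \cite{CHY}), which we now prove. Let $u,\tilde u\in C^0(\bar\Omega)$ be local minimizers with $u\le\tilde u$ on $\Gamma$. By Theorem \ref{reg}, for $\delta>0$ the function $\psi=(u-\tilde u-\delta)^+$ is Lipschitz with compact support in some $U\Subset\Omega$. We have
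$$
\F(u-\psi,U)+\F(\tilde u+\psi,U)=\F(u,U)+\F(\tilde u,U).
$$
By minimality, $\F(u-\psi,U)=\F(u,U)\le\F(u-\psi/2,U)$. This forces equality almost everywhere in $|2P-D\psi|\le|P|+|P-D\psi|$, and so $d\psi\wedge P=0$. By (\ref{comm}), $D\psi=0$. Hence $\psi=0$ for all $\delta$, that is, $u\le\tilde u$.\qed

\noindent\emph{Proof of Theorem \ref{liou}:}
Using (\ref{transl}), and replacing $(u,J)$ by $(-u,-J)$ if necessary, we may assume that $\inf u=0$. Let $u_R(x)=R^{-2}u(Rx)$, where $R$ is so large that $u_R(0)\le1$. By (\ref{minest}) for $(-u_R,-J)$, we have $|Du_R|\le\exp(C(1+u_R))$ in $B_{1/2}$. Thus $u_R\le2$ and $|Du_R|\le C$ in a ball $B_c$ with $c=c(n)>0$. Since $R$ is arbitrary, it follows that
\be\label{growth}
u\le CR^2\quad\mbox{and}\quad|Du|\le CR\quad\mbox{in } B_R\mbox{ for all large } R.
\ee

By the proof of Theorem \ref{reg}, $u_R$ has a field $\nu$ as in (\ref{cal}) on $B_4$. Let $\nu_0=Jx/|x|$. The field $V=\nu-\nu_0$ is divergence free, and
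$$
e:=\<V,Du_R\>=(|P|+|x|)(1-\<\nu,\nu_0\>)\ge\tfrac12|x||V|^2.
$$
Since $Du_R\wedge\nu_0=|P|\,V\wedge\nu_0$, we obtain from (\ref{growth}) that
$$
|V|^2+|Du_R\wedge\nu_0|^2\le Ce\qquad\mbox{on }\{1/2<|x|<4\}.
$$
Let $\zeta$ be a cutoff in this annulus and let $f=\Theta(u_R)$, with $\Theta$ smooth and convex. Testing $\dv V=0$ with $\zeta^2\Theta'(u_R)(f-k)^+$ gives
\be\label{cacc}
\int_{\{f>k\}}\zeta^2|Df\wedge\nu_0|^2\le C\int_{\{f>k\}}(f-k)^2|D\zeta|^2.
\ee

By (\ref{lef}), the hyperplane field $\nu_0^\perp$ is nowhere integrable, hence bracket generating. H\"ormander's subelliptic estimate \cite{H} and the Sobolev embedding then give $q>2$ such that $\|g\|_q\le C(\|Dg\wedge\nu_0\|_2+\|g\|_2)$ for $g$ supported in the annulus. Let $A_s=\{2-s<|x|<2+s\}$. By this inequality, (\ref{cacc}) and the inequalities of H\"older and Chebyshev, $m(k,s)=\|(f-k)^+\|^2_{L^2(A_s)}$ satisfies (\ref{it}) with $\theta=1-2/q$. Applying (\ref{it2}) to multiples of $f$ yields
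\be\label{sup}
\max_{|x|=2}f\le k+C\|(f-k)^+\|_{L^2(A_1)}\qquad\mbox{for all } k\in\R.
\ee

First take $f(x)=-\log(u(Rx)+1/R)$, for which $\Theta''=(\Theta')^2$. Testing $\dv V=0$ with $\zeta^2\Theta'(u_R)$ gives $\|Df\wedge\nu_0\|_{L^2(A_1)}\le C$. By (\ref{comm}) with $P=Jx$, it follows that $\|Df\|_{H^{-1}(A_1)}\le C$. If $c_R$ is the mean of $f$ on $A_1$, Ne\v cas' inequality \cite{N} gives
$$
\|f-c_R\|_{L^2(A_1)}\le C\|Df\|_{H^{-1}(A_1)}\le C.
$$
By (\ref{sup}), $\max_{|x|=2}f\le c_R+C$. Constants are local minimizers, so the comparison principle shows that the extrema of $u$ on a ball are attained on its boundary. In particular, $\min_{|x|=2R}u\to0$ as $R\to\infty$. Therefore $c_R\to\infty$, and for each $k>0$ the measure of $\{x\in A_1:u(Rx)>k\}$ tends to zero.

Now take $f(x)=u(Rx)$ in (\ref{sup}). For $G(R)=\max_{\bar B_R}(u-k)^+$ we obtain $G(2R)\le G(4R)/8$ for all large $R$. By (\ref{growth}), $G(R)\le8^{-i}G(2^iR)\to0$ as $i\to\infty$. Thus $u\le k$ for every $k>0$, and $u=0$.\qed

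\begin{remark}\label{sharp}{\rm
As in the Euclidean case \cite{F}, the exponential in Theorem \ref{grad} is sharp. Let $H=0$, $0<\e\le1$ and $M\ge22$. On $B_1\cap\{x_1>0\}$ consider
$$
\psi=M+10(\log x_1+|x|^2-1).
$$
The first component of $D\psi+Jx$ is at least $9/x_1$, and the remaining part has length at most $21$. Hence the matrix $a$ of $\psi$ satisfies $a^{11}\le442x_1^2/81<6x_1^2$. Since $\tr a\ge3$,
$$
a^{ij}\psi_{ij}=10\big(2\tr a-a^{11}/x_1^2\big)>0.
$$
In the same way, $-\psi(-x)$ is a strict supersolution on the other half ball.

Let $u$ solve (\ref{pde}) in $B_1$ with smooth data $\varphi$ such that $|\varphi|\le M$ and $\varphi=\pm M$ where $\pm x_1\ge e^{-M/5}$. Then $|u|\le M$, and comparison with the two barriers gives
$$
\pm u(\pm e^{-M/20}e_1)\ge M/2-10.
$$
Thus $\sup_{B_{1/2}}|Du|\ge e^{M/20}$. Letting $\e\to0$ gives local minimizers with the same property.}
\end{remark}

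\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara. \emph{Functions of bounded variation and free discontinuity problems.} Oxford University Press, 2000.

\bibitem{BFP} A. Baldi, B. Franchi and P. Pansu. \emph{$L^1$-Poincar\'e inequalities for differential forms on Euclidean spaces and Heisenberg groups.} Adv. Math. \textbf{366} (2020), 107084.

\bibitem{BDM} E. Bombieri, E. De Giorgi and M. Miranda. \emph{Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche.} Arch. Rational Mech. Anal. \textbf{32} (1969), 255--267.

\bibitem{CCM} L. Capogna, G. Citti and M. Manfredini. \emph{Smoothness of Lipschitz minimal intrinsic graphs in Heisenberg groups $\He^n$, $n>1$.} J. Reine Angew. Math. \textbf{648} (2010), 75--110.

\bibitem{CHY} J.-H. Cheng, J.-F. Hwang and P. Yang. \emph{Existence and uniqueness for $p$-area minimizers in the Heisenberg group.} Math. Ann. \textbf{337} (2007), 253--293.

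\bibitem{DLR} M. Dajczer, J. H. de Lira and J. Ripoll. \emph{An interior gradient estimate for the mean curvature equation of Killing graphs and applications.} J. Anal. Math. \textbf{129} (2016), 91--103.

\bibitem{F} R. Finn. \emph{New estimates for equations of minimal surface type.} Arch. Rational Mech. Anal. \textbf{14} (1963), 337--375.

\bibitem{GT} D. Gilbarg and N. Trudinger. \emph{Elliptic partial differential equations of second order.} Springer, 2001.

\bibitem{GPPV} G. Giovannardi, A. Pinamonti, J. Pozuelo and S. Verzellesi. \emph{The prescribed mean curvature equation for $t$-graphs in the sub-Finsler Heisenberg group $\He^n$.} Adv. Math. \textbf{451} (2024), 109788.

\bibitem{H} L. H\"ormander. \emph{Hypoelliptic second order differential equations.} Acta Math. \textbf{119} (1967), 147--171.

\bibitem{K} N. Korevaar. \emph{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation.} Proc. Sympos. Pure Math. \textbf{45}, Part 2 (1986), 81--89.

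\bibitem{N} J. Ne\v cas. \emph{Sur les normes \'equivalentes dans $W^{(k)}_p(\Omega)$ et sur la coercivit\'e des formes formellement positives.} In \'Equations aux d\'eriv\'ees partielles, Presses de l'Universit\'e de Montr\'eal, 1966, 102--128.

\bibitem{P} S. D. Pauls. \emph{Minimal surfaces in the Heisenberg group.} Geom. Dedicata \textbf{104} (2004), 201--231.

\bibitem{PSTV} A. Pinamonti, F. Serra Cassano, G. Treu and D. Vittone. \emph{BV minimizers of the area functional in the Heisenberg group under the bounded slope condition.} Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{14} (2015), 907--935.

\bibitem{PV} J. Pozuelo and S. Verzellesi. \emph{Existence and uniqueness of $t$-graphs of prescribed mean curvature in Heisenberg groups.} Preprint, 2024.

\bibitem{R} M. Rumin. \emph{Formes diff\'erentielles sur les vari\'et\'es de contact.} J. Differential Geom. \textbf{39} (1994), 281--330.

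\bibitem{SV} F. Serra Cassano and D. Vittone. \emph{Graphs of bounded variation, existence and local boundedness of non-parametric minimal surfaces in Heisenberg groups.} Adv. Calc. Var. \textbf{7} (2014), 409--492.

\bibitem{TT} O. Tapiola and X. Tolsa. \emph{Connectivity conditions and boundary Poincar\'e inequalities.} Anal. PDE \textbf{17} (2024), 1831--1870.

\end{thebibliography}
\end{document}
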